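\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\hyp}{{}_2F_1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}

\title[Equilibria on balls are global minimizers]{Equilibria on Balls and Global Minimizers for the Aggregation Equation with General Power-Law Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Carrillo and Huang found steady states of the aggregation equation with kernel $|x|^a/a-|x|^b/b$ for even integers $a$, and conjectured that they minimize the interaction energy. We extend the construction to all real exponents and prove the conjecture in this generality: in every dimension, the steady state is the unique global minimizer, up to translation, whenever it is nonnegative. The solutions in different dimensions are fractional integrals or derivatives of a single eigenfunction. They are nonnegative up to a critical dimension, above which no equilibrium has a ball as its support.
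\end{abstract}

\maketitle

\section{Introduction}

In many models of collective motion, individuals repel each other at short distances and attract each other at long distances. The shape of a large flock is then described by a steady state of the aggregation equation $\rho_t=\nabla\cdot(\rho\nabla K*\rho)$. This equation is a gradient flow of the interaction energy
\[
\mathcal E[\rho]=\iint K(x-y)\,d\rho(x)\,d\rho(y),
\]
so the minimizers of $\mathcal E$ among probability measures on $\R^d$ are of particular interest. We consider the kernels
\begin{equation}\label{eq:K}
K(x)=\frac{|x|^a}{a}-\frac{|x|^b}{b},\qquad -d<b<a,\quad b<2,
\end{equation}
where $|x|^0/0$ means $\log|x|$. Minimizers exist and all of them have compact support \cite[Theorem 1.4]{CCP}. A minimizer $\rho$ with energy $E$ satisfies \cite{BCLR}
\begin{equation}\label{eq:EL}
K*\rho=E\ \ \rho\text{-a.e.},\qquad K*\rho\le E\ \text{ on }\supp\rho,\qquad K*\rho\ge E\ \text{ a.e.}
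\end{equation}

For even integers $a$, Carrillo and Huang \cite{CH} solved $K*\rho=E$ on a ball $B_R$ by densities of the form $(R^2-|x|^2)^{1-(b+d)/2}$ times a polynomial. They conjectured that these are global minimizers, and that the boundary exponent $1-(b+d)/2$ persists for other attractions. They also observed, numerically when $a>4$, that the solutions turn negative near the origin as $b$ grows.

Later progress rests mostly on convexity. For $2\le a\le4$, a compactly supported solution of \eqref{eq:EL} is the unique minimizer up to translation \cite{Lopes,CS,Frank}; see \cite[Proposition 2.1]{Shu1} for this formulation. This settles the conjecture for $a=2$ and $a=4$ \cite{CV,CS,Frank,Shu1}, and it determines when the minimizer is a sphere in this range \cite{FM}. Shu \cite{Shu1} found the minimizers for $(a,b)=(3,2-d)$ with $d$ odd and for $(3,1-d)$ with $d$ even, and recorded the minimality of the remaining solutions of \cite{CH} as open. Uniqueness is also known for $a$ slightly outside $[2,4]$ \cite{Shu2}, and for $d=1$, $b\le1\le a$ by displacement convexity (see \cite{CCH}). For Newtonian repulsion $b=2-d$, radial steady states were obtained from a principal eigenvalue problem in \cite{FHK,FH}. Numerical solutions for general exponents appear in \cite{GCO}, and explicit solutions in external fields in \cite{BFMS}.

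Our starting point is that every repulsion $|x|^b$ is Newtonian in the real ``dimension'' $2-b$. Put
\[
\nu=1-\frac b2,\qquad\gamma=\frac{a-b}2,
\]
and define $T=T_{\nu,\gamma}$ by $Tf(u)=\int_0^1k(u,v)f(v)v^{\nu-1}dv$, where $k=k_{\nu,\gamma}$ is the symmetric kernel with
\begin{equation}\label{eq:k}
k(u,v)=v^{\gamma-\nu}\,\hyp(\nu-\gamma,1-\gamma;\nu;u/v),\qquad u<v.
\end{equation}
The largest eigenvalue $\lambda$ of $T$ is positive and simple, with a positive eigenfunction $h$ (Lemma~\ref{lem:h}). We normalize it by $\int_0^1hu^{\nu-1}du=\Gamma(\nu)$, and set
\begin{equation}\label{eq:q}
q_\theta(u)=h(1)-\int_u^1h'(v)\Big(\frac{1-u}{v-u}\Big)^{\theta}dv,\qquad
\theta_*=\sup\{\theta<1:q_\theta\ge0\text{ on }[0,1)\}.
\end{equation}
None of these objects depends on $d$. In dimension $d$ we take $\theta=\frac{b+d}2-1$ and, if $\theta<1$,
\begin{equation}\label{eq:rho}
\rho_d(x)=\frac{(1-|x|^2/R^2)^{-\theta}\,q_\theta(|x|^2/R^2)}{\pi^{d/2}R^d\,\Gamma(1-\theta)}\,\mathbf 1_{B_R}(x),\qquad
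R^{a-b}=\frac{\Gamma(\frac{a-b}2)\Gamma(\frac{b+d}2)}{\lambda\,\Gamma(\frac{a+d}2)}.
\end{equation}
If $\theta=1$, then $\rho_d$ is the density $-\pi^{-d/2}R^{-d}h'(|x|^2/R^2)$ on $B_R$ plus the mass $h(1)/\Gamma(d/2)$ spread uniformly over $\partial B_R$.

\begin{thm}\label{thm}
Let $d\ge1$, $-d<b<\min(a,2)$ and $\theta=\frac{b+d}2-1$.
\begin{enumerate}
\item[(i)] We have $\theta_*=1$ if $a\le2$, and $0<\theta_*<1$ if $a>2$. If $a\ge4$, positivity is first lost at the origin: $\theta_*$ is the unique root in $(0,1)$ of $\int_0^1h'(v)v^{-\theta_*}dv=h(1)$.
\item[(ii)] If $\theta\le\theta_*$, then $\rho_d$ is a probability measure, $K*\rho_d$ is constant in $B_R$, and the global minimizers of $\mathcal E$ are exactly the translates of $\rho_d$. If also $\theta<1$, then $\rho_d(x)\sim C(R-|x|)^{1-(b+d)/2}$ as $|x|\uparrow R$, with $C>0$.
\item[(iii)] If $\theta>\theta_*$, no probability measure $\mu$ on a closed ball has $K*\mu$ constant a.e.\ in that ball. In particular, no minimizer has a ball as its support.
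\end{enumerate}
\end{thm}

Thus every minimizer whose support is a ball is a translate of $\rho_d$, and the critical dimension is $2-b+2\theta_*$. For even $a$ the function $h$ is a polynomial and $\rho_d$ is the solution of \cite{CH}, so the minimality conjecture holds whenever that solution is nonnegative.

The theorem covers the ranges $a<2$ and $a>4$, where the convexity argument is not available. Instead, we write the energy of an arbitrary measure as an average of energies of its projections to a dimension chosen according to $(a,b)$. Shu \cite{Shu1} used projections to relate radial steady states in consecutive dimensions, and suggested using them to find minimizers in higher dimensions. Convexity restricted to a ball, as in Lemma~\ref{lem:ball} below, was introduced in \cite{Shu2}.

Section~\ref{sec:op} collects the identities for $T$, with the longer derivations left to the appendices. Section~\ref{sec:ss} constructs the steady states and proves (i) and (iii). Minimality is proved in Section~\ref{sec:1d} for one-dimensional problems and in Section~\ref{sec:hd} in general. We close with some open questions.

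\section{A Fredholm operator and its integral identities}\label{sec:op}

Functions on $[0,1]$ are extended by zero to the right, and $\mathcal D=C_c^\infty([0,1))$. Let
\[
I^zf(u)=\frac1{\Gamma(z)}\int_u^\infty(v-u)^{z-1}f(v)\,dv,\qquad
\ip fg_z=\frac1{\Gamma(z)}\int_0^1fg\,u^{z-1}du .
\]
For $f,g\in\mathcal D$, integration by parts extends both expressions to entire functions of $z$. The $I^z$ form a group of bijections of $\mathcal D$ that commute with differentiation. For $\kappa,z>0$, Fubini's theorem gives
\begin{equation}\label{eq:A}
\ip{I^zf}Z_\kappa=\ip f{A_{\kappa,z}Z}_{\kappa+z},\qquad
A_{\kappa,z}Z(u)=\int_0^1Z(tu)\frac{t^{\kappa-1}(1-t)^{z-1}}{B(\kappa,z)}\,dt,
\end{equation}
and $A_{\kappa,z}u^i=(\kappa)_iu^i/(\kappa+z)_i$.

For $0<\gamma<\nu$, Euler's integral for $\hyp$ shows that $k>0$ and
\begin{equation}\label{eq:fact}
T_{\nu,\gamma}=\Gamma(\gamma)A_{\nu-\gamma,\gamma}I^\gamma .
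\end{equation}
This is the classical factorization of radial Riesz potentials \cite{Rubin}. For $f,g\in\mathcal D$ it yields
\begin{equation}\label{eq:form}
\ip{Tf}g_\nu=\Gamma(\gamma)\ip{I^\gamma f}{I^\gamma g}_{\nu-\gamma},\qquad
(Tf)'=-Sf',\quad S:=\frac{\gamma-\nu}\nu\,T_{\nu+1,\gamma}.
\end{equation}
It also yields
\begin{equation}\label{eq:matrix}
\ip{T(1-u)^i}{(1-u)^j}_\nu=\frac{i!\,j!\,\Gamma(\gamma)\,\Gamma(i+j+2\gamma+1)}{\Gamma(i+\gamma+1)\Gamma(j+\gamma+1)\Gamma(i+j+\gamma+\nu+1)} .
\end{equation}
By the bound \eqref{eq:kbound} and analytic continuation, \eqref{eq:form} and \eqref{eq:matrix} hold for all $\gamma>0$. Note that $T_{\nu,\gamma}$ is positive semidefinite if $\gamma\le\nu$.

Write $Sf(u)=\int_0^1s(u,v)f(v)\,dv$. The kernel $s$ is continuous off the diagonal of $[0,1]^2$, and \eqref{eq:kbound} gives
\begin{equation}\label{eq:sbound}
|s(u,v)|\le C|u-v|^{\epsilon-1},\qquad\epsilon=\tfrac12\min(\gamma,1).
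\end{equation}
Hence $S$ is compact on $L^1(0,1)$. The extension by zero of $f\in W^{1,1}(0,1)$ has derivative $f'-f(1)\delta_1$, so approximation in \eqref{eq:form} gives
\begin{equation}\label{eq:der}
(Tf)'=f(1)\,s(\cdot,1)-Sf' .
\end{equation}
Therefore $T$ is compact on $W^{1,1}$. It is also symmetric for the continuous scalar product $\ip\cdot\cdot_\nu$. By Lax's theorem on symmetrizable operators \cite{Lax}, $T$ is then compact and self-adjoint on the completion $L^2(u^{\nu-1}du)$, and its eigenfunctions with nonzero eigenvalue lie in $W^{1,1}$. The same applies to $S$, with $\nu+1$ in place of $\nu$. By \eqref{eq:matrix} with $i=j=0$, the largest eigenvalue $\lambda$ of $T$ is positive.

The next two lemmas are proved in Appendix~\ref{app:h}.

\begin{lem}\label{lem:h}
The eigenvalue $\lambda$ is simple and $h>0$ on $[0,1]$. The function $h$ is nonincreasing if $a\le2$, and nondecreasing and nonconstant if $a>2$. Its derivative is continuous on $[0,1)$, with $|h'(u)|\le C(1-u)^{\epsilon-1}$. Moreover, $\lambda+S\ge c>0$ on $L^2(u^\nu du)$.
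\end{lem}

\begin{lem}\label{lem:y}
If $a\ge4$, then $(1-u)h'(u)/h(u)$ is decreasing on $[0,1)$.
\end{lem}

\section{Exact steady states in all dimensions}\label{sec:ss}

\subsection{Construction of the solutions}
We work in $\R^m$ for any integer $m\ge1$, allowing $m\le-b$. The distribution $\Lambda_p=\Gamma(\frac m2)|x|^p/\Gamma(\frac{m+p}2)$ is entire in $p$. With the convention $\Lambda_0/0=\log|x|$, it satisfies $\Delta(\Lambda_p/p)=2\Lambda_{p-2}$. Define
\[
W_m=\frac{\Gamma(\gamma)}\lambda\,\frac{\Lambda_a}a-\frac{\Lambda_b}b,\qquad\theta_m=\frac m2-\nu .
\]
Then $\theta_d=\theta$. The radius in \eqref{eq:rho} is chosen so that $K(Rx)$ is a positive multiple of $W_d(x)$ plus a constant.

We say that $\varphi(x)=\pi^{-m/2}f(|x|^2)$ has \emph{profile} $f$. Its mass is $\ip f1_{m/2}$, and its orthogonal projection to $\R^{m'}$ has profile $I^{(m-m')/2}f$.

Let $\varphi,\chi$ have profiles $f,g\in\mathcal D$. The mean of $|x-y|^p$ over $|y|^2=v$ is $k_{m/2,(m+p)/2}(|x|^2,v)$; see \cite[Section 3]{FM}, or the binomial series if $m=1$. So \eqref{eq:form} gives
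\[
(\Lambda_p*\varphi,\chi)=\ip{I^{(m+p)/2}f}{I^{(m+p)/2}g}_{-p/2}
\]
for $-m<p<0$, and by continuation for all $p$. Taking $p=a-2$ and $p=b-2$, and using \eqref{eq:form} again, we obtain the basic identity
\begin{equation}\label{eq:key}
-(\Delta W_m*\varphi,\chi)=\frac2\lambda\ip F{(\lambda-T)G}_\nu,\qquad F=I^{\theta_m}f,\quad G=I^{\theta_m}g .
\end{equation}
Here $T$ comes from the attraction and the identity operator from the repulsion. If $W_m(x)$ is replaced by $W_m(Lx)$, then $\lambda-T$ is replaced by a positive multiple of $\lambda-L^{a-b}T$.

For $\theta_m\le1$, let $\sigma_m$ be the radial measure with profile
\[
I^{1-\theta_m}\big(h(1)\delta_1-h'\big).
\]
Then $\rho_d$ is $\sigma_d$ dilated by $R$, and the projection of $\sigma_d$ to $\R^m$ is $\sigma_m$. Since $I^1(h(1)\delta_1-h')=h$, formula \eqref{eq:A} shows that $\sigma_m$ has mass $\ip h1_\nu=1$.

Approximate $h(1)\delta_1-h'$ weakly by elements of $\mathcal D$. By \eqref{eq:A} we may pass to the limit in \eqref{eq:key}, which therefore holds with $\varphi=\sigma_m$ and $F=h$. The right side then vanishes. Thus $W_m*\sigma_m$ is radial and harmonic in $B_1$, and so
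\begin{equation}\label{eq:steady}
W_m*\sigma_m\ \text{ is constant in }B_1 .
\end{equation}

\subsection{Positivity and behavior at the boundary}\label{sec:pos}
The bound on $h'$ gives $q_\theta(u)=h(1)+O((1-u)^\epsilon)$. Since $h(1)>0$, this proves the boundary asymptotics in (ii).

If $a\le2$, then $h'\le0$. Hence $\theta_*=1$, and $\sigma_m\ge0$ whenever $\theta_m\le1$.

If $a>2$, then $q_\theta(u)$ is continuous and nonincreasing in $\theta$. As $\theta\to0$ it tends uniformly to $h>0$. As $\theta\to1$ it tends to $-\infty$ wherever $h'(u)>0$. Hence $0<\theta_*<1$, and $\sigma_m\ge0$ exactly when $\theta_m\le\theta_*$.

Let $a\ge4$ and $0<\theta<1$. Integration by parts gives
\[
\frac{q_\theta(u)}{h(u)}=1-\theta\int_0^1\Big(\frac{h(u+(1-u)t)}{h(u)}-1\Big)\frac{dt}{t^{1+\theta}} .
\]
By Lemma~\ref{lem:y}, $\log h$ is concave in the variable $-\log(1-u)$. In that variable, $u\mapsto u+(1-u)t$ is a translation to the right. So $q_\theta/h$ is nondecreasing, and $q_\theta\ge0$ if and only if $q_\theta(0)\ge0$. Since $q_\theta(0)$ is strictly decreasing in $\theta$, this proves (i). It also shows that
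\begin{equation}\label{eq:mono}
\rho_d\text{ is radially nondecreasing in }B_R\quad\text{if }a\ge4\text{ and }0<\theta\le\theta_* .
\end{equation}

\begin{rem}
The bound \eqref{eq:sbound} is locally uniform in $(a,b)$, so $T$ depends continuously on $(a,b)$ in the operator norm of $W^{1,1}$. Hence $\lambda$ and $h$ vary continuously, the bound on $h'$ is locally uniform, and $\theta_*$ is locally bounded away from zero. For every $d$ and every $a>2-d$, part (ii) therefore covers all $b\in(-d,2-d]$ and an interval beyond $2-d$.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm}(iii)]
Suppose that $\mu$ is such a measure. After averaging over rotations and dilating, $\mu$ is radial, lives on $\overline B_1$, and $W_d(L\,\cdot)*\mu$ is constant in $B_1$ for some $L>0$. As $\theta>0$, the formula $\int Z\,d\zeta=\int A_{\nu,\theta}Z(|x|^2)\,d\mu$ defines a probability measure $\zeta$ on $[0,1]$ with no atom at $1$. Approximating $\mu$ weakly in \eqref{eq:key}, we get
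\[
\int(\lambda-L^{a-b}T)G\,d\zeta=0
\]
for $G\in\mathcal D$. By bounded pointwise approximation on $[0,1)$, this holds for all $G\in W^{1,1}$.

The choice $G=h$ gives $L=1$. The range of $\lambda-T$ in $W^{1,1}$ is the orthogonal complement of $h$, so $d\zeta=hu^{\nu-1}du/\Gamma(\nu)$. If $\theta>1$, this says that $I^\theta f=h$ for the profile $f$ of $\mu$. That is impossible, since $I^\theta f(u)\to0$ as $u\to1$. If $\theta\le1$, then $\mu$ and $\sigma_d$ have the same moments by \eqref{eq:A}. So $\sigma_d=\mu\ge0$, contradicting $\theta>\theta_*$.
\end{proof}

\subsection{The cases when $a$ is even or $a=b+2$}
If $a=2n$, then for all $u,v$,
\[
k(u,v)=\sum_{i=0}^{n-1}c_iu^iv^{n-1-i},\qquad c_i=\binom{n-1}i\frac{\Gamma(\gamma)\Gamma(\nu)}{\Gamma(\gamma-i)\Gamma(\nu+i)} .
\]
Hence $h=\sum_{i<n}h_iu^i$, where $(h_i)$ is the Perron eigenvector of the positive matrix $\big(c_i/(\gamma-i+j)\big)_{i,j}$. The ansatz of \cite{CH} corresponds to polynomial eigenfunctions of $T$, and the solution selected there has positive moments. That eigenfunction is not orthogonal to $h$, so it equals $h$.

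For $n\ge2$, the number $\theta_*$ is the root in $(0,1)$ of $\sum_ih_i/(\theta_*-i)=0$. For example, $a=4$ gives $h\propto1+\sqrt{(6-b)/(2-b)}\,u$, and $\theta\le\theta_*$ becomes the condition $b\le(2+2d-d^2)/(d+1)$ of \cite{CH}.

If $a=b+2$ and $b\ne0$, then $k=\max(u,v)^{1-\nu}$. The eigenvalue problem reads $\lambda(uh''+\nu h')=\frac b2h$ with $h'(1)=\frac b2h(1)$. So $h$ is a multiple of the Bessel function ${}_0F_1(\nu;\kappa u)$. Here $\kappa=b/(2\lambda)$ is the zero of ${}_0F_1(-\frac b2;\cdot)$ closest to the origin among those with the sign of $b$.

For other exponents we have no closed form for $h$, but \eqref{eq:matrix} gives all its Rayleigh--Ritz matrices explicitly.

\subsection{The energy on the unit ball}
Let $\mathcal H_m$ consist of the compactly supported elements of the Sobolev space $H^{-(m+b)/2}(\R^m)$. A smooth truncation of $W_m$ has Fourier transform $O((1+|\xi|)^{-m-b})$. Thus $Q_m[\eta]=(W_m*\eta,\eta)$ is continuous on the elements of $\mathcal H_m$ supported in a fixed ball. If $b<0$, or if $\eta$ has mass zero, its repulsive part is
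\begin{equation}\label{eq:rep}
Q^{\rm r}_m[\eta]=\frac{2^b}{\Gamma(\nu)}\int_0^\infty\!\!\int_{S^{m-1}}|\hat\eta(r\omega)|^2\,d\omega\,\frac{dr}{r^{1+b}},
\end{equation}
where $d\omega$ has mass one. For $b>-m$, a compactly supported probability measure has finite energy exactly when it lies in $\mathcal H_m$, and its $W_m$-energy is then $Q_m$.

We will only need the following three situations, in each of which $\sigma_m\in\mathcal H_m$: $m\le-b<m+1$, where $\sigma_m$ is Lipschitz; $-m<b\le2-m$, where it is bounded; and $m=1$, $b>0$.

\begin{lem}\label{lem:ball}
In these situations the following hold.
\begin{enumerate}
\item[(a)] If $Q_m\ge0$ on the functions of mass zero in $C_c^\infty(B_L)$, then $L\le1$.
\item[(b)] Let $\eta\in\mathcal H_m$ have mass zero and support in $\overline B_1$, and be radial if $m\ge2$. Then $Q_m[\eta]\ge0$.
\item[(c)] Let $\mu\in\mathcal H_m$ be a probability measure on $\overline B_1$, radial if $m\ge2$. Then $Q_m[\mu]>Q_m[\sigma_m]$ unless $\mu=\sigma_m$.
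\end{enumerate}
\end{lem}

\begin{proof}
For $\varphi$ and $F$ as in \eqref{eq:key},
\begin{equation}\label{eq:two}
\sum_iQ_m[\partial_i\varphi]=\frac2\lambda\ip F{(\lambda-T)F}_\nu,\qquad
Q_m[\Delta\varphi]=\frac{8\nu}\lambda\ip{F'}{(\lambda+S)F'}_{\nu+1}.
\end{equation}
For the second identity, note that $I^{\theta_m}$ maps the profile $4(uf''+\frac m2f')$ of $\Delta\varphi$ to $4(uF''+\nu F')$. Then integrate by parts and use \eqref{eq:form}.

If $L>1$, the form of $\lambda-L^{a-b}T$ takes negative values on $\mathcal D$. The first identity, dilated by $L$, now gives (a).

Every radial test function of mass zero in $B_1$ is of the form $\Delta\varphi$. So Lemma~\ref{lem:h} gives $Q_m\ge(c/\lambda)Q_m^{\rm r}$ on such functions. If $m=1$, odd test functions are of the form $\varphi'$, and even and odd functions are orthogonal for $Q_1$. Shrinking and mollifying $\eta$ proves (b), with strict inequality for radial $\eta\ne0$.

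The same approximation and \eqref{eq:steady} give $Q_m[\mu]-Q_m[\sigma_m]=Q_m[\mu-\sigma_m]\ge0$. This proves (c), except when $m=1$ and $\mu=\sigma_1+\psi'$ with $\psi$ even, supported in $[-1,1]$, and $Q_1[\psi']=0$.

In that case choose odd test functions $\varphi_j'\to\psi'$ in $\mathcal H_1$. Since $Q_1^{\rm r}[\varphi']=2\ip FF_\nu$, the corresponding $F_j$ converge in $L^2(u^{\nu-1}du)$. By \eqref{eq:two} the limit is $th$ for some $t\in\R$. Comparing moments by \eqref{eq:A} gives $\psi=t\sigma_1$. But $\mu\ge0$ forces $|\psi'|\le\sigma_1$. So $|\psi(x)|\le\int_x^1\sigma_1=o(\sigma_1(x))$ as $x\uparrow1$, and $t=0$.
\end{proof}

It remains to remove the restrictions on support and symmetry. We will prove the following property for a suitable $m\le d$.
\begin{itemize}
\item[$(P_m)$] Every probability measure $\mu\in\mathcal H_m$ satisfies $Q_m[\mu]\ge Q_m[\sigma_m]$, with equality only for translates of $\sigma_m$.
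\end{itemize}
When $b>-m$, the kernel $W_m$ is a rescaling of \eqref{eq:K} in $\R^m$. So minimizers exist, have compact support and satisfy \eqref{eq:EL}.

\section{Global minimizers in one dimension}\label{sec:1d}

Here we treat $a\ge1$. The range $a<1$ is included in Section~\ref{sec:planes}.

\subsection{The case when $-1<b\le1\le a$ or $1<b<a<2$}\label{sec:gap}
In this case $\sigma_1\ge0$. Let $\mu$ be a minimizer and $\Phi=W_1*\mu-Q_1[\mu]$. We first show that $\supp\mu$ is an interval. Otherwise its complement has a bounded component $J$. By \eqref{eq:EL} and monotone convergence, $\Phi\ge0$ in $J$ and $\Phi$ tends to $0$ at both ends of $J$.

If $b\le1\le a$, then $W_1''>0$ away from the origin. So $\Phi$ is strictly convex in $J$, a contradiction.

If $1<b<a<2$, then $W_1''(x)=\int_0^\infty e^{-p|x|}(C_1p^{1-a}-C_2p^{1-b})\,dp$ with $C_1,C_2>0$. The bracket has the sign of $p_0-p$ for some $p_0>0$. Hence $\Phi''''<p_0^2\Phi''$ in $J$, and $\Phi''$ has no negative local minimum there. Since $\Phi\in C^1(\R)$ is nonnegative, $\Phi=\Phi'=0$ at the ends of $J$. So $\Phi''\ge0$ at points arbitrarily close to each end, and therefore throughout $J$. This forces $\Phi=0$ in $J$, contradicting the strict inequality.

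After a translation, $\supp\mu=[-L,L]$. We claim that $Q_1\ge0$ on test functions of mass zero in $(-L,L)$.

Suppose first that $b>0$. Minimality gives $Q_1[w\mu]\ge0$ for bounded $w$ with $\int w\,d\mu=0$. Such measures approximate any of our test functions weakly, and $W_1$ is continuous, so the claim follows.

Suppose next that $b\le0$, so that $a\ge1$. A mollification $\tilde\mu$ of $\mu$ at a small scale satisfies $\tilde\mu>0$ and $W_1''*\tilde\mu=0$ on any prescribed compact subinterval of $(-L,L)$. Our test function can then be written as $(w\tilde\mu)'$, with $w$ smooth and supported in such a subinterval. Therefore
\[
Q_1[(w\tilde\mu)']=\frac12\iint W_1''(x-y)\big(w(x)-w(y)\big)^2\tilde\mu(x)\tilde\mu(y)\,dx\,dy\ge0,
\]
because the distribution $x^2W_1''$ is a nonnegative locally integrable function.

Lemma~\ref{lem:ball}(a) now gives $L\le1$, and Lemma~\ref{lem:ball}(c) gives $\mu=\sigma_1$. This proves $(P_1)$.

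\subsection{The case when $1<b<2\le a$ and $\sigma_1\ge0$}\label{sec:lp}
We return to the kernel $K$ and the density $\rho=\rho_1$, with energy $E$. The function $\Phi=K*\rho-E$ is $C^1$ and vanishes on $[-R,R]$, and
\[
\Phi''=(a-1)|x|^{a-2}*\rho-(b-1)|x|^{b-2}*\rho .
\]
The right side vanishes a.e.\ in $(-R,R)$, so it is nonnegative at $x=R$ by Fatou's lemma. For $x\ge R$ the first convolution is nondecreasing and the second is strictly decreasing. Hence $\Phi''>0$ for $|x|>R$, and $\rho$ satisfies \eqref{eq:EL}. For $a\le4$, the convexity result quoted in the introduction gives $(P_1)$.

Let $a>4$. We split $K-E$ into a positive definite function and a nonnegative function. Certificates of this type were used for interaction energies in \cite{BS}.

For a signed measure $\eta$ of mass $M$ on $[-R,R]$, Lemma~\ref{lem:ball}(b) gives
\[
\iint(K(x-y)-E)\,d\eta\,d\eta=\mathcal E[\eta-M\rho]\ge0 .
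\]
Krein's theorem \cite{Krein} states that a continuous positive definite function on a symmetric interval extends to one on $\R$. So there is a real, even, continuous, positive definite $f$ on $\R$ with $f=K-E$ on $[-2R,2R]$. Since $\iint f(x-y)\,d\rho\,d\rho=0$, Bochner's theorem gives $f*\rho=0$ on $\R$. Thus $g=K-E-f$ vanishes on $[-2R,2R]$ and $g*\rho=\Phi$. We claim that
\begin{equation}\label{eq:g}
g(x)>0\qquad\text{for }|x|>2R .
\end{equation}

First, $f\le f(0)=-E$, so $g\ge K$. Next, $\Phi'(R)=0$ and $K'<0$ on $(0,1)$ imply $2R\ge1$. Finally, the positive zero of $K$ is $(a/b)^{1/(a-b)}$. Its logarithm is the mean of $1/t$ over $[b,a]$, so this zero is at most $4^{1/3}<7/4$. This proves \eqref{eq:g} for $|x|\ge7R/2$.

For $t>0$ put $G(t)=g(2R+t)$, $\Psi(t)=\Phi(R+t)$ and $r(t)=\rho(t-R)$, and extend these functions by zero to $t\le0$. Then $G*r=\Psi$. Write $r=r_1+r_2$, where $r_1=r\mathbf 1_{(0,R)}$. By \eqref{eq:mono}, $r_1$ is nonincreasing on $(0,\infty)$. So $p\int_0^\infty e^{-pt}r_1\,dt$ is a Bernstein function of $p$, and its reciprocal is the Laplace transform of a measure $U\ge0$ on $[0,\infty)$ \cite{SSV}. This means that $U*r_1=1$ on $(0,\infty)$. In particular $U([0,t))>0$ for all $t>0$, and
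\[
\int_0^tG=\big(U*(\Psi-G*r_2)\big)(t).
\]

For $t\le R$ we have $(G*r_2)(t)=0$, so $G=U*\Psi'$ is nondecreasing on $(-\infty,R]$. For $t\le3R/2$, the symmetry $r(R+\tau)=r(R-\tau)$ gives
\[
(\Psi-G*r_2)(t)=\Psi(t)-\Psi(t-R)+\int_0^{R/2}G(t-R-\tau)\big(r(\tau)-r(R-\tau)\big)\,d\tau .
\]
The integral is nondecreasing in $t$, because $r(\tau)\ge r(R-\tau)$. Hence $G\ge U*(\Psi'-\Psi'(\cdot-R))>0$ on $(0,3R/2]$, and \eqref{eq:g} is proved.

For any compactly supported probability measure $\mu$ we now have
\[
\mathcal E[\mu]-E=\iint(f+g)(x-y)\,d\mu\,d\mu\ge0 .
\]
By \eqref{eq:g}, equality forces $\supp\mu$ to have diameter at most $2R$. Lemma~\ref{lem:ball}(c) then gives $(P_1)$.

\section{Global minimizers in higher dimensions}\label{sec:hd}

In the next two cases $\theta_m<0$, so $\sigma_m\ge0$. It suffices to show that every minimizer is, up to translation, a radially nonincreasing function. Indeed, such a function is bounded below on compact subsets of the ball $B_L$ that carries it. Its second variation then gives the hypothesis of Lemma~\ref{lem:ball}(a). So $L\le1$, and Lemma~\ref{lem:ball}(c) shows that the minimizer is $\sigma_m$.

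\subsection{The case when $-m<b<a<2-m$}\label{sec:planes}
We use moving planes in an integral form, in the spirit of \cite{CLO}. Put $\beta=(m+b)/2$, so that $0<\beta<\beta+\gamma<1$. After a rescaling, convolution with the kernel $W$ acts on measures of mass zero as the multiplier $|\xi|^{-2\beta}-|\xi|^{-2\beta-2\gamma}$. Let $\mu$ be a minimizer with barycenter $0$, and let $\Phi=W*\mu-Q[\mu]$.

Comparing $\mu$ with $\frac12(\mu+\mu(\cdot-z))$ gives $Q[\mu-\mu(\cdot-z)]\le0$, that is,
\[
\int\big(|\xi|^{-2\beta}-|\xi|^{-2\beta-2\gamma}\big)|e^{iz\cdot\xi}-1|^2|\hat\mu|^2d\xi\le0 .
\]
Divide by $|z|^2$ and let $z\to0$ along the axes. Fatou's lemma gives $|\xi|^{1-\beta}\hat\mu\in L^2$, so $\mu\in L^2$. By \eqref{eq:EL}, $\mu$ and $\Phi$ are the positive and negative parts of $\zeta=\mu-\Phi$.

For $\tau>0$ let $\Pi=\{x_1>\tau\}$, and let $\bar x$ be the reflection of $x$ in $\partial\Pi$. Set
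\[
\omega(x)=\mu(x)-\mu(\bar x),\qquad\Psi(x)=\Phi(x)-\Phi(\bar x),\qquad\Sigma_\tau=\{x\in\Pi:\zeta(x)\ge\zeta(\bar x)\}.
\]
Then $\omega\ge0\ge\Psi$ on $\Sigma_\tau$, and $\omega\le0\le\Psi$ on $\Pi\setminus\Sigma_\tau$.

The sets $\Sigma_\tau$ are bounded, locally uniformly in $\tau>0$. To see this, let $e=W*\mu-W$. Since the barycenter is $0$, we have $e=O(|x|^{a-2})$ and $\nabla e=O(|x|^{a-3})$ at infinity. Use the second bound if $x_1-\tau\le|x|/4$ and the first otherwise. For large $x\in\Pi$ this gives $|e(x)-e(\bar x)|\le C(x_1-\tau)|x|^{a-3}$. On the other hand, $W(x)-W(\bar x)\ge c\tau(x_1-\tau)|x|^{a-2}$. Hence $\Psi(x)>0$ for large $x\in\Pi$.

The semigroup $P_t=e^{-t(-\Delta)^\beta}$ has a radially decreasing probability kernel. On functions that are odd about $\partial\Pi$, it therefore acts through a nonnegative symmetric kernel on $\Pi$ of mass at most one. Thus
\[
\int_{\Sigma_\tau}P_t\Psi\ge-\int_\Pi\Psi_-=\int_{\Sigma_\tau}\Psi .
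\]
As $t\to0$, we have $t^{-1}(\Psi-P_t\Psi)\to\omega-(-\Delta)^{-\gamma}\omega$ in $L^2+L^\infty$, as the Fourier transform shows. The operator $(-\Delta)^{-\gamma}$ is convolution with a locally integrable, strictly decreasing radial function $V$. So $j(x,y)=V(x-y)-V(x-\bar y)$ is positive on $\Pi\times\Pi$, and we obtain
\begin{equation}\label{eq:kato}
\int_\Pi\omega_++\int_{\Sigma_\tau}\!\int_\Pi j(x,y)\,\omega_-(y)\,dy\,dx\le\int_{\Sigma_\tau}\!\int_\Pi j(x,y)\,\omega_+(y)\,dy\,dx .
\end{equation}

Let $\mathcal T$ be the set of $\tau>0$ for which $\omega_+=0$ in $\Pi$. It is closed in $(0,\infty)$ and contains all large $\tau$. Let $\tau\in\mathcal T$. Since $\int_\Pi(x_1-\tau)\omega=-\tau$, we have $\omega_-\ne0$ in $\Pi$, and \eqref{eq:kato} gives $|\Sigma_\tau|=0$. Continuity of translations in $L^1_{\rm loc}$ then gives $|\Sigma_{\tau'}|\to0$ as $\tau'\to\tau$. So for $\tau'$ near $\tau$, the right side of \eqref{eq:kato} is at most $\frac12\int_\Pi\omega_+$, and $\tau'\in\mathcal T$. Hence $\mathcal T=(0,\infty)$.

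The direction was arbitrary. So $\mu(x)\le\mu(\bar x)$ a.e.\ in every half-space whose closure misses the origin, which means that $\mu$ is radially nonincreasing. This proves $(P_m)$.

\subsection{The case when $-m-1<b\le-m<a$}\label{sec:rearr}
Now \eqref{eq:rep} is a positive multiple of $\|(-\Delta)^{\beta/2}\eta\|_2^2$, with $\beta=-(m+b)/2\in[0,\frac12)$. The attractive kernel is locally integrable and strictly increasing in $|x|$.

Fix $\ell\ge1$, and minimize $Q_m$ over the probability densities in $\mathcal H_m$ supported in $\overline B_\ell$. The attraction is a compact form on $L^2(B_\ell)$. On probability densities its modulus is at most $\delta\|\eta\|_2^2+C_\delta$ for any $\delta>0$. So a minimizer exists.

Symmetric decreasing rearrangement does not increase the repulsion \cite{AL}. It strictly decreases the attraction unless the density is a translate of its rearrangement \cite[Theorem 3.9]{LL}. Every minimizer is therefore a translate of a radially nonincreasing one, and hence of $\sigma_m$. As $\ell$ is arbitrary, $(P_m)$ holds.

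\subsection{Reduction by projection}
We now complete the proof of Theorem~\ref{thm}(ii). Since $\theta\le\theta_*$, we have $\sigma_m\ge0$ for all $m\le d$. Choose $m$ as follows.
\begin{itemize}
\item If $b>-1$, take $m=1$. Then $(P_1)$ holds by Section~\ref{sec:planes} when $a<1$, and by Section~\ref{sec:gap} or~\ref{sec:lp} when $a\ge1$.
\item If $b\le-1$ and $a>-\lfloor-b\rfloor$, take $m=\lfloor-b\rfloor$ and use Section~\ref{sec:rearr}.
\item If $b\le-1$ and $a\le-\lfloor-b\rfloor$, take $m=\lfloor-b\rfloor+1$ and use Section~\ref{sec:planes}.
\end{itemize}
In all cases $1\le m\le d$, $a>-m$, and $(P_m)$ holds.

For $O\in O(d)$, let $\mu_O$ be the image of $\mu$ under the map $\pi_O$ that takes the first $m$ coordinates of $Ox$. For $p>-m$, a Beta integral shows that the average of $\Lambda_p(\pi_Ox)$ over $O$ is the kernel $\Lambda_p(x)$ of $\R^d$. The same holds for the logarithm, up to an additive constant. If $b\le-m$, the corresponding statement for the repulsion follows from \eqref{eq:rep}, since $\hat\mu_O$ is the restriction of $\hat\mu$ to an $m$-plane. So $\sigma_d$ has finite energy, and every probability measure $\mu\in\mathcal H_d$ satisfies
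\[
Q_d[\mu]-Q_d[\sigma_d]=\int_{O(d)}\big(Q_m[\mu_O]-Q_m[\sigma_m]\big)\,dO\ge0 .
\]
If $\mu$ is a minimizer with barycenter $0$, then equality holds, and $\mu_O=\sigma_m$ for a.e.\ $O$. Hence $\hat\mu=\hat\sigma_d$. Together with \eqref{eq:steady} and Section~\ref{sec:pos}, this proves (ii).\qed

\section{Further discussion and open problems}

Theorem~\ref{thm} confirms that the boundary exponent depends only on the repulsion. For every attraction exponent, the density \eqref{eq:rho} vanishes on $\partial B_R$ if $b<2-d$, jumps there if $b=2-d$, and is unbounded if $b>2-d$. For $a<2$ and $b=4-d$, a positive fraction of the mass sits on $\partial B_R$.

Two questions about the threshold remain. For $2<a<4$ it is characterized by \eqref{eq:q}, but we have not shown that the first zero of $q_\theta$ is at the origin. Nor have we shown that, for fixed $a$ and $d$, the values of $b$ with $\theta\le\theta_*$ form a single interval.

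Beyond the threshold we prove only that the support is not a ball. An annulus is expected at first when $a>2$ \cite{CH,DS}. The formula \eqref{eq:rho} does not describe these minimizers.

\appendix

\section{Hypergeometric identities}

The $i$-th Taylor coefficient of the hypergeometric function in \eqref{eq:k} is $O(i^{-2\operatorname{Re}\gamma})$, locally uniformly in $\nu>0$ and $\gamma\in\mathbb C$. Hence, for $0<\epsilon<\min(1,2\operatorname{Re}\gamma)$,
\begin{equation}\label{eq:kbound}
|k(u,v)|\le Cv^{\operatorname{Re}\gamma-\nu}(1-u/v)^{\epsilon-1},\qquad u<v .
\end{equation}
In particular, $T$ maps bounded functions to continuous functions on $[0,1]$.

Euler's transformation $\hyp(A,B;C;t)=(1-t)^{C-A-B}\hyp(C-A,C-B;C;t)$ shows that $\hyp(A,B;C;\cdot)>0$ on $[0,1)$ if $C>0$ and $C\ge A,B$. Termwise differentiation gives
\begin{equation}\label{eq:kj}
\partial_u^jk=\begin{cases}
\dfrac{(\nu-\gamma)_j(1-\gamma)_j}{(\nu)_j}\,v^{\gamma-\nu-j}\,\hyp(\nu-\gamma+j,1-\gamma+j;\nu+j;\frac uv),&u<v,\\[8pt]
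(-1)^j(\nu-\gamma)_j\,u^{\gamma-\nu-j}\,\hyp(\nu-\gamma+j,1-\gamma;\nu;\frac vu),&u>v.
\end{cases}
\end{equation}
Both hypergeometric factors are positive if $\gamma\ge\max(j,1)$. If $j<2\gamma-1$, Gauss's formula for $\hyp(A,B;C;1)$ shows that the two lines have the same finite limit at $u=v$.

\section{Derivation of the properties of the eigenfunction}\label{app:h}

\begin{proof}[Proof of Lemma~\ref{lem:h}]
By \eqref{eq:der}, every eigenfunction $h$ for $\lambda$ satisfies
\begin{equation}\label{eq:hp}
(\lambda+S)h'=h(1)\,s(\cdot,1).
\end{equation}
The iterated kernels of $S$ are continuous off the diagonal, obey \eqref{eq:sbound}, and are eventually continuous everywhere. Iterating \eqref{eq:hp} gives the stated regularity of $h'$.

\emph{The case $\gamma\le\nu$, that is, $a\le2$.} Here $k>0$. Comparing $h$ with $|h|$ in the Rayleigh quotient shows that $\lambda$ is simple and $h=Th/\lambda>0$. Since $s\le0$, formula \eqref{eq:der} shows that $T$ preserves nonnegative nonincreasing functions. As $T\ge0$, the iterates $\lambda^{-n}T^n1$ converge to a positive multiple of $h$. So $h$ is nonincreasing.

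\emph{The case $\gamma>\nu$, $\gamma\ge1$.} By \eqref{eq:kj}, $k$ is positive and nondecreasing in $u$, strictly so for $u>v$. Again $\lambda$ is simple and $h>0$, and now $h$ is increasing.

\emph{The case $\nu<\gamma<1$.} Here $k$ may change sign, but $s\ge0$ and $S\ge0$. So $\lambda+S$ is bijective on $W^{1,1}$. It then has dense range in $L^1$, and is bijective there by the Fredholm alternative. Thus \eqref{eq:hp} shows that $h(1)$ determines $h$, and $\lambda$ is simple. Take $h(1)>0$.

To prove $h'\ge0$, we identify $S$ with a potential operator. Put $\kappa=\nu+1-\gamma>0$. For $-\kappa<\operatorname{Re}z<0$, the factorization \eqref{eq:fact} gives
\[
\int_0^\infty s(u,v)v^{z-\gamma}dv=\frac{C\,u^z}{\phi(z)},\qquad
\phi(z)=\frac{\Gamma(\gamma-z)\,\Gamma(\kappa+\gamma+z)}{\Gamma(-z)\,\Gamma(\kappa+z)},\quad C>0 .
\]
For $0<\gamma<1$ and $\kappa>0$ there is a L\'evy process $X$ with $\mathbb Ee^{zX_t}=e^{-t\phi(z)}$. It is the hypergeometric process with parameters $(1,\gamma,\kappa,\gamma)$ of \cite{KP}. Let $Y_t=ue^{X_t}$ and $dN_t=C\lambda^{-1}Y_t^\gamma\mathbf 1_{\{Y_t\le1\}}dt$, with $N_0=0$. Uniqueness of Mellin transforms gives $\lambda^{-1}Sw(u)=\mathbb E\int_0^\infty w(Y_t)\,dN_t$. For bounded $w\ge0$, the Feynman--Kac formula then gives
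\[
(\lambda+S)^{-1}Sw(u)=\mathbb E\int_0^\infty e^{-N_t}w(Y_t)\,dN_t\ge0 .
\]
Let $w\to\delta_1$. Then $Sw\to s(\cdot,1)$ in $L^1$, so $h'\ge0$. Also $h'\ne0$, by \eqref{eq:hp}.

By \eqref{eq:der}, $T1$ is strictly increasing. Chebyshev's integral inequality gives
\[
\lambda\ip h1_\nu=\ip h{T1}_\nu>\ip h1_\nu\,\frac{\ip{T1}1_\nu}{\ip11_\nu}.
\]
The last quotient is at most $\lambda$, so $\ip h1_\nu>0$. A second use of Chebyshev's inequality gives $\lambda h(0)=\Gamma(\nu)\ip h{u^{\gamma-\nu}}_\nu>0$. Hence $h>0$.

\emph{The bound on $\lambda+S$.} If $\nu\le\gamma\le\nu+1$, then $S\ge0$ and there is nothing to prove. Otherwise $k>0$, and by compactness it suffices to exclude $Sf=-\lambda'f$ with $\lambda'\ge\lambda$ and $f\ne0$.

Given such an $f$, put $\psi(u)=\int_u^1f$. By \eqref{eq:der}, $\lambda'\psi-T\psi$ is a constant $c_0$, and we may assume $c_0\ge0$. Testing with $\psi_-$ gives
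\[
0\le c_0\ip1{\psi_-}_\nu\le-\ip{T\psi_+}{\psi_-}_\nu\le0 .
\]
So either $\psi\ge0$, or $\psi\le0$ and $c_0=0$. Changing sign in the second case, we have $\psi\ge0$ and $c_0\ge0$. Then $0=\lambda'\psi(1)=c_0+T\psi(1)>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:y}]
For $a=4$ the function $h$ is affine and increasing, and the claim is clear. For $a>4$ write $\gamma-\nu=N+e$, with an integer $N\ge1$ and $0<e\le1$. Put $k_j=v^{\nu-1}\partial_u^jk$ and $s_j=\partial_u^js$. By \eqref{eq:kj}, for $j\le N$ these kernels are positive off the diagonal, continuous across it, and $O(v^{\nu-1})$. Hence $h^{(j)}>0$ for $j\le N$, and $h\in C^{N+1}$ by \eqref{eq:hp}. Define $y_j=(1-u)h^{(j+1)}/h^{(j)}$ for $0\le j\le N$. We must show that $y_0$ decreases.

\emph{Step 1: $y_N\le1$.} Differentiate \eqref{eq:hp} $N$ times. Using $s_Nh'\ge0$ and $1-u\ge(v-u)_+$, we get
\begin{align*}
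\lambda(1-u)h^{(N+1)}(u)&\le(1-u)s_N(u,1)h(1)-\int_u^1(v-u)s_N\,h'(v)\,dv\\
&=\int_u^1\partial_v[(v-u)s_N]\,h(v)\,dv .
\end{align*}
Since $\lambda h^{(N)}=\int_0^1k_Nh\,dv$, it suffices to prove $\partial_v[(v-u)s_N]\le k_N$ for $v>u$.

Let $c=\nu+N$, $\delta=\nu+e$ and $t=u/v$. By \eqref{eq:kj}, for some $C>0$,
\[
k_N=Cv^{\delta-1}\hyp(-e,1-\delta;c;t),\qquad s_N=\frac ec\,Cv^{\delta-1}\hyp(1-e,1-\delta;c+1;t).
\]
Comparing coefficients gives $\partial_v[(v-u)s_N]=(c+\delta)s_N-ek_N$. After Euler's transformation, $(c+\delta)s_N$ and $k_N$ are power series in $t$ with positive coefficients, multiplied by the same positive factor. The ratio of their $i$-th coefficients is
\[
\frac{e(c+\delta)}{c+\delta-1}\cdot\frac{c+\delta-1+i}{c+i}.
\]
This is monotone in $i$, with extreme values $e+e\delta/c$ and $e+e/(c+\delta-1)$. Both are at most $1+e$, which proves Step 1.

\emph{Step 2: the values at the origin.} For $p>0$, the function
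\[
M(p)=p\int_0^1hv^{p-1}dv=h(1)-\int_0^1v^ph'\,dv
\]
is positive and concave. So $M(p-1)/M(p)$ is nondecreasing for $p>1$. By \eqref{eq:kj}, for $j\le N-1$,
\[
y_j(0)=\frac{(\gamma-\nu-j)(\gamma-j)}{\nu+j}\,\frac{M(\gamma-j-1)}{M(\gamma-j)},
\]
and this decreases with $j$.

\emph{Step 3: downward induction.} We have $(1-u)y_j'=y_jz_j$, where $z_j=y_{j+1}-y_j-1$, and $y_j>0$ for $j<N$. Step 1 gives $y_{N-1}'<0$. Suppose that $y_{j+1}'<0$ for some $j\le N-2$. Then $z_j'<-y_jz_j/(1-u)$, and $z_j(0)<0$ by Step 2. So $z_j<0$ on $[0,1)$, and $y_j'<0$. Descending to $j=0$ completes the proof.
\end{proof}

\end{document}
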